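\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\hw}{e^{it\sqrt{-\Delta}}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\bH}{\mathbf{H}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title[Endpoint $L^p-L^q$ local smoothing]{Endpoint $L^p-L^q$ local smoothing estimates for the wave equation via tangency counting}
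\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We remove the $\varepsilon$-loss of derivatives from the $L^p-L^q$ local smoothing estimates for the wave equation in $\R^n\times\R$, $n\ge2$, at all exponents where this is possible. These include the critical line for $q>\frac{2n}{n-1}$ and the diagonal for $p>\frac{2n}{n-1}$. The proof starts from the local smoothing and square function estimates with $\varepsilon$-loss, and combines them with a power saving in a count of tangencies.
\end{abstract}

\maketitle

\section{Introduction}

Let $n\ge2$. Solutions of the Cauchy problem for $(\partial_t^2-\Delta)u=0$ in $\R^n\times\R$ are assembled from the half-wave propagator
\[
\hw f(x):=\frac1{(2\pi)^n}\int_{\R^n}e^{i(x\cdot\xi+t|\xi|)}\widehat f(\xi)\ud\xi .
\]
Its behaviour at a fixed time is classical \cite{Peral,Miyachi,Brenner}. If $1<p\le q<\infty$ and $p'\le q$, then
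\begin{equation*}
\|\hw f\|_{L^q_{-\bar s_{p,q}}(\R^n)}\lesssim_t\|f\|_{L^p(\R^n)},\qquad
\bar s_{p,q}:=(n-1)\Big(\frac12-\frac1q\Big)+\frac1p-\frac1q .
\end{equation*}
Averaging in time recovers some of the lost derivatives, and the \emph{local smoothing} problem asks for which $\sigma$ one has
\begin{equation}\label{eq:LS}
\Big(\int_1^2\|\hw f\|_{L^q_{-\bar s_{p,q}+\sigma}(\R^n)}^q\ud t\Big)^{1/q}\lesssim\|f\|_{L^p(\R^n)}.
\end{equation}
The focusing and Knapp examples force
\[
\sigma\le\sigma_{p,q}:=\min\Big\{\frac1q,\ \frac{n-1}2\Big(\frac1{p'}-\frac1q\Big)\Big\}.
\]
The next statement goes back to Sogge \cite{Sogge} for $p=q$, and to \cite{SS,TV} for $p<q$.

\begin{conjecture}\label{conj}
If $1<p\le q<\infty$ and $p'<q$, then \eqref{eq:LS} holds for $\sigma<\sigma_{p,q}$.
\end{conjecture}

The two terms in $\sigma_{p,q}$ agree on the \emph{critical line} $\frac1q=\frac{n-1}{n+1}\frac1{p'}$. It joins $P_1$ to $P_*$ in the $(\frac1p,\frac1q)$-plane, where
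\[
P_0=(0,0),\quad P_1=(1,0),\quad P_2=\Big(\frac12,\frac12\Big),\quad P_*=\Big(\frac1{q_*},\frac1{q_*}\Big),\qquad q_*:=\frac{2n}{n-1}.
\]
Beltran and Saari \cite{BS} proved Conjecture \ref{conj} on this line for $q\ge\frac{2(n^2+6n-1)}{(n-1)(n+5)}$. On the diagonal, decoupling \cite{Wolff00,BD} gives $p\ge\frac{2(n+1)}{n-1}$, and this range was enlarged for $n\ge3$ in \cite{GHLW,Wang1}. The estimate at $P_*$, from which the entire conjecture follows, was proved by Guth, Wang and Zhang \cite{GWZ} for $n=2$, and recently by OpenAI \cite{OAI} in every dimension.

This paper concerns the endpoint $\sigma=\sigma_{p,q}$, a question left open in \cite[footnote 1]{BS}. It does not follow by interpolation from the results just listed. On the diagonal it was proved by Heo, Nazarov and Seeger \cite{HNS} for $n\ge4$ and $p>\frac{2(n-1)}{n-3}$; see also \cite{LeeSeeger}. For $n=2,3$ it was open for every finite $p>q_*$ (see \cite[\S1.1]{GHLW}). On the critical line, bilinear restriction theory gives endpoint bounds for frequency localised data when $q>\frac{2(n^2+2n-1)}{n^2-1}$; see \cite{Lee03,CLL}. In the negative direction, Besicovitch sets show that the endpoint fails if $2<p=q\le q_*$; see \cite{WolffSurvey}. Our main result is that there are no other exceptions. We write
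\[
s_{p,q}:=\bar s_{p,q}-\sigma_{p,q}=\max\Big\{\frac{n-1}2+\frac1p-\frac{n+1}q,\ \frac{n+1}2\Big(\frac1p-\frac1q\Big)\Big\}.
\]

\begin{theorem}\label{thm:main}
Let $n\ge2$, $1<p\le q<\infty$ and $p'<q$. If $p<q$ or $p>\frac{2n}{n-1}$, then \eqref{eq:LS} holds with $\sigma=\sigma_{p,q}$. Moreover,
\begin{equation}\label{eq:Besov}
\|\hw f\|_{L^q(\R^n\times[1,2])}\lesssim\|f\|_{B^{s_{p,q}}_{p,q}(\R^n)}.
\end{equation}
\end{theorem}

Since $q\ge\max\{p,2\}$, we have $L^p_s\subset B^s_{p,q}$, so the first assertion follows from the second. We use the following two theorems as black boxes.

\begin{thmA}[{\cite{GWZ} for $n=2$; \cite[Theorem 1.2]{OAI} for $n\ge3$}]
If $\lambda\ge1$ and $\widehat f$ is supported where $|\xi|\sim\lambda$, then for all $\varepsilon>0$
\[
\|\hw f\|_{L^{q_*}(\R^n\times[1,2])}\lesssim_\varepsilon\lambda^\varepsilon\|f\|_{L^{q_*}(\R^n)}.
\]
\end{thmA}

\begin{thmB}[{\cite{GWZ} for $n=2$; \cite[Theorem 1]{Temur} for $n\ge3$}]
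Let $L\ge1$ and let $\{e_j\}\subset S^{n-1}$ be $L^{-1/2}$-separated. If $\widehat F_j(\xi,\tau)$ is supported where $|\xi|\sim1$, $\big|\frac{\xi}{|\xi|}-e_j\big|\lesssim L^{-1/2}$ and $|\tau-|\xi||\lesssim L^{-1}$, then for all $\varepsilon>0$
\[
\Big\|\sum_jF_j\Big\|_{L^{q_*}(\R^{n+1})}\lesssim_\varepsilon L^\varepsilon\Big\|\Big(\sum_j|F_j|^2\Big)^{1/2}\Big\|_{L^{q_*}(\R^{n+1})}.
\]
\end{thmB}

The references \cite{OAI,Temur} are preprints, and the second builds on the first; an exposition of \cite{OAI} is given in \cite{Wang2}. They are needed only for the case $n\ge3$ of Theorem \ref{thm:main}. The case $n=2$ and our next theorem rest on journal results alone.

Following \cite{BS}, let $\Phi^+_{\rm conic}$ be the class of real functions $\varphi$ which are smooth on $\R^n\setminus\{0\}$, homogeneous of degree one, and whose Hessian has $n-1$ positive eigenvalues. Write $U_\varphi f(x,t):=e^{it\varphi(D)}f(x)$.

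\begin{theorem}\label{thm:general}
Let $n\ge2$ and $\varphi\in\Phi^+_{\rm conic}$. If $\frac{2(n+1)}{n-1}<q<\infty$ and $q'<p\le q$, then
\[
\|U_\varphi f\|_{L^q(\R^n\times[1,2])}\lesssim\|f\|_{B^{s_{p,q}}_{p,q}(\R^n)}.
\]
\end{theorem}

On the diagonal this extends the range of \cite{HNS,LeeSeeger} in every dimension. We make no claim for general $\varphi$ when $q\le\frac{2(n+1)}{n-1}$.

The main work is on the diagonal. By duality, one must bound the set where a sum of spherical waves with centres in a set $E\subset\R^{n+1}$ exceeds a height $M$. As in Tao's $\varepsilon$-removal lemma \cite{TaoBR}, we apply the lossy estimates only at a scale $L=M^{O(1)}$. As in \cite{HNS}, the parts of $E$ of dimension larger than one are discarded, because their waves live on a small set. For $n\ge4$ the remaining waves are almost orthogonal for reasons of decay, but for $n=2,3$ they are not. We show instead that tangencies between distant spheres can be discarded too (Proposition \ref{prop:tangency}). For $n=2$ this requires a power saving over Wolff's bound $N^{3/2+\varepsilon}$ \cite{Wolff00} for $N\approx\delta^{-1}$ circles at resolution $\delta$. A saving for well-spaced circles was obtained in \cite{MO}; here no spacing may be assumed. Once the tangencies are gone, the energy carried by the rays through $E$ can be followed across all scales with no loss. The critical line is then reached by the bilinear method of \cite{TVV,Lee03}.

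\subsubsection*{Structure of the paper}
In \S\ref{sec:initial} we reduce the diagonal estimates to Proposition \ref{prop:main}. Kernel bounds are collected in \S\ref{sec:planks}, and tangencies are counted in \S\ref{sec:tangency}. The lossy estimates enter in \S\ref{sec:small}, and Proposition \ref{prop:main} is proved in \S\ref{sec:energy}. After a Lorentz rescaling argument in \S\ref{sec:Lorentz}, the two theorems are proved in \S\ref{sec:proof}.

\subsubsection*{Notation}
We set $m:=n-1$ and write points of $\R^{n+1}$ as $z=(x,t)=(x_1,x',t)$ with $x'\in\R^m$. For $y\in\R^n$, $z-y$ means $(x-y,t)$. We put
\[
\beta(p):=m\Big(\frac12-\frac1p\Big),\qquad \gamma(p,q):=\frac m{p'}-\frac{n+1}q ,
\]
so that the critical line is $\gamma=0$. The exponent $N$ may be taken arbitrarily large and $\varepsilon>0$ arbitrarily small, and implicit constants may depend on both. The number of $r$-balls needed to cover a set $Y$ is $N_r(Y)$.

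\section{Initial reductions}\label{sec:initial}

\subsection{Dyadic decomposition}
Let $\varphi\in\Phi^+_{\rm conic}$ and let $(\Pi_k)_{k\ge0}$ be an inhomogeneous Littlewood--Paley decomposition. The kernel of $U_\varphi\Pi_0$ is $O((1+|x|)^{-n-1})$ for bounded $t$, so this piece is harmless. For $k\ge1$ consider
\begin{equation}\label{eq:dyadic}
\|U_\varphi\Pi_kf\|_{L^q(\R^n\times[1/2,4])}\lesssim2^{ks}\|f\|_p .
\end{equation}
By stationary phase, for $t\in[1/2,4]$ the kernel of $U_\varphi\Pi_k$ is bounded by
\begin{equation}\label{eq:stdkernel}
C_N2^{k(n+1)/2}\big(1+2^k\dist(x,t\Sigma)\big)^{-N},\qquad\Sigma:=-\nabla\varphi(S^{n-1}).
\end{equation}
This and Plancherel's theorem give \eqref{eq:dyadic} with $s=s_{p,q}$ at $P_0$, $P_1$ and $P_2$. If $\gamma(p,q)\ge0$, scaling shows that \eqref{eq:dyadic} with $s=s_{p,q}$ is equivalent to
\begin{equation}\label{eq:scaled}
\|U_\varphi f\|_{L^q(\R^n\times[R,2R])}\lesssim R^{\beta(p)}\|f\|_p,\qquad R\ge1,\quad\supp\widehat f\subset\{\tfrac12\le|\xi|\le2\}.
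\end{equation}
The dyadic pieces are summed with the sharp maximal function, as in \cite{PRS}.

\begin{proposition}\label{prop:sum}
Suppose that \eqref{eq:dyadic} holds for some $(p_1,q_1,s_1)$ with $1\le p_1\le q_1<\infty$. Let $(\frac1p,\frac1q,s)$ lie on the open segment joining $(\frac1{p_1},\frac1{q_1},s_1)$ to $(0,0,\frac{n-1}2)$ or to $(1,0,\frac{n+1}2)$. Then $U_\varphi$ maps $B^s_{p,q}$ into $L^q(\R^n\times[1,2])$.
\end{proposition}

\begin{proof}
Let $\chi\in C_c^\infty((1/2,4))$ equal $1$ on $[1,2]$ and put $T_k:=2^{-ks}\chi(t)U_\varphi\Pi_k$. Let $A_rF(z)$ be the mean of $|F|$ over the ball $B(z,r)\subset\R^{n+1}$, and $O_rF(z)$ the mean oscillation of $F$ over that ball. We claim that, for some $\epsilon>0$,
\begin{equation}\label{eq:osc}
\|O_rT_kf\|_q\lesssim\min\{2^kr,(2^kr)^{-\epsilon}\}\|f\|_p .
\end{equation}
By interpolation \eqref{eq:dyadic} holds for $(p,q,s)$, so $\|\nabla T_kf\|_q\lesssim2^k\|f\|_p$. Poincar\'e's inequality gives the first bound.

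For the second, assume $2^kr\ge1$ and note that $O_r\le2A_r$. The operator $A_rT_k$ is uniformly bounded at $(p_1,q_1,s_1)$. By interpolation it suffices to gain $(2^kr)^{-1/2}$ at the other end of the segment, with $s$ taking its value there. At $(1,0,\frac{n+1}2)$, \eqref{eq:stdkernel} shows that the mean of the modulus of the kernel of $T_k$ over any $r$-ball is $O((2^kr)^{-1})$. At $(0,0,\frac{n-1}2)$, fix an $r$-ball $B$ and let $|f|\le1$. Let $Y$ be the set of $y$ with $\dist(x-y,t\Sigma)\le r$ for some $(x,t)\in B$ with $t\in[1/2,4]$. Then $|Y|\lesssim\max\{r,r^n\}$, and Plancherel's theorem gives
\[
\frac1{|B|}\int_B|T_k(f\one_Y)|^2\lesssim r^{-n-1}\min\{r,1\}2^{-km}|Y|\lesssim(2^kr)^{-1}.
\]
By \eqref{eq:stdkernel}, $|T_k(f\one_{Y^c})|\lesssim(2^kr)^{-1}$ on $B$. This proves \eqref{eq:osc}.

For a finite sum $F=\sum_kT_kf_k$, the Fefferman--Stein sharp function satisfies
\[
F^\#\lesssim\sum_{l\in\Z}\Big(\sum_k\big(O_{2^{l-k}}T_kf_k\big)^q\Big)^{1/q}.
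\]
Hence $\|F\|_q\lesssim\|F^\#\|_q\lesssim(\sum_k\|f_k\|_p^q)^{1/q}$ by \eqref{eq:osc}. Take $f_k=2^{ks}\sum_{|j-k|\le2}\Pi_jf$.
\end{proof}

\subsection{A quantitative class of phases}
Fix constants $D\ge1$ and $D_\alpha$. Let $\bH$ be the class of smooth $h:\R^m\to\R$ with
\[
h(0)=0,\quad\nabla h(0)=0,\quad D^{-1}I\le\nabla^2h\le DI,\quad|\partial^\alpha h|\le D_\alpha\ \text{ for }|\alpha|\ge3 .
\]
Implicit constants may depend on $\bH$, but not on $h\in\bH$. Put $\bar h(\xi):=\xi_1h(\xi'/\xi_1)$ and
\[
V_hf(\cdot,t):=\big(e^{it\bar h}\widehat f\,\big)^\vee,\qquad\Xi_a:=\{\xi:a^{-1}\le\xi_1\le a,\ |\xi'|\le a\xi_1\}.
\]
Fix smooth cutoffs $0\le b,\tilde b\le1$ with $b=1$ on $\Xi_4$, $\supp b\subset\Xi_5$, $\tilde b=1$ on $\Xi_5$ and $\supp\tilde b\subset\Xi_6$.

An \emph{$L$-family} is a collection of functions $F_\omega$ on $\R^{n+1}$, indexed by an $L^{-1/2}$-separated subset of $\R^m$, such that
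\[
\supp\widehat F_\omega\subset\{(\xi,\tau):\xi\in\Xi_6,\ |\xi'/\xi_1-\omega|\le L^{-1/2},\ |\tau-\bar h(\xi)|\le L^{-1}\}.
\]
The decoupling theorem \cite[\S\S7--8]{BD} (see also \cite{BHS}) implies that every $L$-family satisfies
\begin{equation}\label{eq:dec}
\Big\|\sum_\omega F_\omega\Big\|_q^q\lesssim L^{1+\varepsilon}\sum_\omega\|F_\omega\|_q^q,\qquad q=\frac{2(n+1)}{n-1}.
\end{equation}
This remains true if the supports are enlarged by fixed factors.

\begin{definition}\label{def:adm}
A pair $(h,q_0)$ with $h\in\bH$ is \emph{admissible} if
\begin{equation}\label{eq:hypLS}
\|V_hf\|_{L^{q_0}(\R^n\times[R,2R])}\lesssim R^{\beta(q_0)+\varepsilon}\|f\|_{q_0},\qquad R\ge1,\quad\supp\widehat f\subset\Xi_6,
\end{equation}
and one of the following holds:
\begin{itemize}
\item[(a)] $q_0=\frac{2(n+1)}{n-1}$;
\item[(b)] $q_0=q_*$, and $\|\sum_\omega F_\omega\|_{q_*}\lesssim L^\varepsilon\|(\sum_\omega|F_\omega|^2)^{1/2}\|_{q_*}$ for all $L$-families.
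\end{itemize}
\end{definition}

\begin{theorem}\label{thm:removal}
If $(h,q_0)$ is admissible and $q_0<q<\infty$, then
\[
\|V_hf\|_{L^q(\R^n\times[R,2R])}\lesssim R^{\beta(q)}\|f\|_q,\qquad R\ge1,\quad\supp\widehat f\subset\Xi_4 .
\]
The constant depends only on $n$, $q$, $\bH$ and the constants in Definition \ref{def:adm}.
\end{theorem}

\subsection{Reduction to a discrete estimate}
Let $K$ be the convolution kernel of $f\mapsto V_h(b\widehat f\,)^\vee$. For $t\sim R$, stationary phase gives $\|K(\cdot,t)\|_1\lesssim R^{m/2}$, and $K(x,t)=O(|x|^{-N})$ for $|x|\ge CR$. Given $f$ and $R$, we write
\[
v(z):=R^{-m/2}\int K(z-y)f(y)\ud y .
\]
Thus $|v|\lesssim\|f\|_\infty$ for $t\sim R$.

\begin{proposition}\label{prop:main}
There is $c=c(n)>0$ with the following property. Let $(h,q_0)$ be admissible and $1\le L\le R^{1/2}$. Let $B\subset\R^n$ be a ball of radius $R$, and let $E\subset B\times[R,2R]$ be $1$-separated. Then there is a set $Z\subset\R^n$ with $|Z|\lesssim L^{-c/2}R^m\#E$ such that
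\begin{equation}\label{eq:main}
\sum_{z\in E}|v(z)|\lesssim L^\varepsilon(\#E)^{1/q_0'}\big(R^{-m}\|f\|_2^2\big)^{1/q_0}+L^{-c/2}\#E
\end{equation}
for every $f\in L^2$ with $|f|\le1$ that vanishes on $Z$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:removal} assuming Proposition \ref{prop:main}]
If $L>R^{1/2}$, then \eqref{eq:main} holds with $Z=\varnothing$. Indeed, \eqref{eq:hypLS} and Bernstein's inequality give $\sum_E|v(z)|^{q_0}\lesssim R^{\varepsilon-m}\|f\|_{q_0}^{q_0}$, and $\|f\|_{q_0}^{q_0}\le\|f\|_2^2$.

Let $\mathcal L$ be the intersection of $B\times[R,2R]$ with a translate of $\Z^{n+1}$, and put
\[
G(y):=R^{m/2}\sum_{z\in\mathcal L}a_zK(z-y),\qquad\text{so that}\qquad\int Gf=R^m\sum_{z\in\mathcal L}a_zv(z).
\]
Suppose that $|a|\le\one_E$ for a nonempty $E\subset\mathcal L$. Then $\|G\|_1\lesssim R^m\#E$. Given $M\ge1$, take $L=M^{4/c}$, and let $Z$ be the corresponding set. Put $F:=\{|G|>M\}\setminus Z$ and define $\phi$ by $|F|=\phi R^m\#E$. Applying \eqref{eq:main} to $f=\one_F\overline G/|G|$ gives
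\[
M\phi\lesssim L^\varepsilon\phi^{1/q_0}+M^{-2},\qquad\text{hence}\qquad\phi\lesssim(L^\varepsilon/M)^{q_0'}+M^{-3}.
\]
Also $|Z|\lesssim M^{-2}R^m\#E$ and $q_0'<2$. Therefore $|\{|G|>M\}|\lesssim M^{-p}R^m\#E$ for all $M\ge1$ and each $p<q_0'$. Together with the $L^1$ bound, this shows that $\|G\|_p^p\lesssim R^m\#E$ for $1\le p<q_0'$.

By real interpolation, $\|G\|_p\lesssim R^{m/p}\|a\|_{\ell^p}$ for all $a$ and $1<p<q_0'$. By duality, $\|v\|_{\ell^q(\mathcal L)}\lesssim R^{-m/q}\|f\|_q$ for $q_0<q<\infty$. Integrating over the translates of the lattice gives
\[
\|R^{m/2}v\|_{L^q(B\times[R,2R])}\lesssim R^{\beta(q)}\|f\|_q .
\]
Finally, cover $\R^n$ by boundedly overlapping balls $B$, apply this estimate to $f\one_{CB}$, and use the decay of $K$ for the remainder.
\end{proof}

\section{Planks and shadows}\label{sec:planks}

For $h\in\bH$, $\omega\in\R^m$ and $d\ge1$, put
\begin{gather*}
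\ell_\omega(z):=x_1+\omega\cdot x'+th(\omega),\qquad\ell'_\omega(z):=\nabla_\omega\ell_\omega(z)=x'+t\nabla h(\omega),\\
|z|_{\omega,d}:=|\ell_\omega(z)|+d^{-1/2}|\ell'_\omega(z)|+d^{-1}|t| .
\end{gather*}
The phase of $V_h$ is $\xi_1\ell_{\xi'/\xi_1}(z)$. The unit ball of $|\cdot|_{\omega,d}$ is a $1\times d^{1/2}\times\dots\times d^{1/2}\times d$ plank around the ray $\ell_\omega=0$, $\ell'_\omega=0$. The norm is nonincreasing in $d$, and Taylor's formula gives
\begin{equation}\label{eq:tilt}
|z|_{\tilde\omega,d}\lesssim(1+d^{1/2}|\omega-\tilde\omega|)^2|z|_{\omega,d}.
\end{equation}
For $\omega_0\in\R^m$ and $0<\theta\le1$, the associated Lorentz rescaling is
\begin{equation}\label{eq:Lorentz}
\begin{gathered}
\tilde z=(\theta^{-2}\ell_{\omega_0}(z),\theta^{-1}\ell'_{\omega_0}(z),t),\\
\tilde h(\tilde\omega)=\theta^{-2}\big(h(\omega_0+\theta\tilde\omega)-h(\omega_0)-\theta\nabla h(\omega_0)\cdot\tilde\omega\big).
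\end{gathered}
\end{equation}
Then $\tilde h\in\bH$. With $\omega=\omega_0+\theta\tilde\omega$, the corresponding forms satisfy $\tilde\ell_{\tilde\omega}(\tilde z)=\theta^{-2}\ell_\omega(z)$ and $\tilde\ell'_{\tilde\omega}(\tilde z)=\theta^{-1}\ell'_\omega(z)$.

If $t>0$, the function $\omega\mapsto\ell_\omega(z)$ has a unique minimum point $\omega_*(z)$. Let $\Gamma(z)$ be the minimum value. Then $\Gamma(z)=x_1+t\Psi(x'/t)$, where $\nabla\Psi(x'/t)=\omega_*(z)$ and $-\nabla^2\Psi\sim I$. Moreover,
\begin{equation}\label{eq:min}
|\ell'_\omega(z)|\sim t|\omega-\omega_*(z)|,\qquad
\ell_{\omega_*(z)}(z-\tilde z)\le\Gamma(z)-\Gamma(\tilde z)\le\ell_{\omega_*(\tilde z)}(z-\tilde z).
\end{equation}
A \emph{shadow} of $z$ is a set
\[
S_{\omega,d}(z;\kappa,\rho):=\{y\in\R^n:|\Gamma(z-y)|\le\kappa,\ |\omega_*(z-y)-\omega|\le\rho d^{-1/2}\}.
\]
Its measure is comparable to $\kappa\rho^mt^md^{-m/2}$.

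\begin{lemma}\label{lem:shadow}
Let $z,\tilde z$ have time coordinates comparable to $T$, and let $k,\rho\ge1$. If $|z-\tilde z|_{\omega,d}\le k$ and $kd\lesssim\rho T$, then
\[
S_{\omega,d}(z;\rho,\rho)\subset S_{\omega,d}(\tilde z;C\rho^2k,C\rho).
\]
\end{lemma}

\begin{proof}
For $y$ in the first set, $|\ell'_\omega(\tilde z-y)|\le|\ell'_\omega(z-y)|+kd^{1/2}\lesssim\rho Td^{-1/2}$. Hence $|\omega_*(\tilde z-y)-\omega|\lesssim\rho d^{-1/2}$. Now \eqref{eq:min} and \eqref{eq:tilt} give $|\Gamma(z-y)-\Gamma(\tilde z-y)|\lesssim\rho^2k$.
\end{proof}

\begin{lemma}\label{lem:kernel}
Let $a\in C^\infty$ be supported in $\Xi_6$, let $\psi\in C_c^\infty(\R^m)$, and put
\[
K_{\omega,d}(z):=\frac1{(2\pi)^n}\int e^{i(x\cdot\xi+t\bar h(\xi))}a(\xi)\psi\big(d^{1/2}(\xi'/\xi_1-\omega)\big)\ud\xi .
\]
Then
\begin{align}
|K_{\omega,d}(z)|&\lesssim d^{-m/2}(1+|t|/d)^N(1+|z|_{\omega,d})^{-N},\label{eq:near}\\
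|K_{\omega,d}(z)|&\lesssim t^{-m/2}\big(1+|\Gamma(z)|+d^{1/2}|\omega_*(z)-\omega|\big)^{-N}\qquad\text{if }t\gtrsim d.\label{eq:far}
\end{align}
\end{lemma}

\begin{proof}
Apply \eqref{eq:Lorentz} with $\omega_0=\omega$ and $\theta=d^{-1/2}$, followed by a dilation by $d^{-1}$. This reduces both bounds to the case $d=1$, $\omega=0$, with a Jacobian $d^{-m/2}$ and a uniformly smooth amplitude. Integration by parts shows that the kernel is then $O(|z|^{-N})$ unless $|x|\lesssim1+|t|$, which gives \eqref{eq:near}. It also gives \eqref{eq:far} when $|\omega_*(z)|$ exceeds a large constant, because then $|x|\gg t$ and $|\Gamma(z)|+|\omega_*(z)|\lesssim(1+|z|)^2$. If $|\omega_*(z)|\lesssim1$, stationary phase in $\xi'/\xi_1$ writes the kernel as $t^{-m/2}\int e^{i\xi_1\Gamma(z)}a_z(\xi_1)\ud\xi_1$, with $a_z$ bounded in $C_c^\infty$. Integrating by parts in $\xi_1$ finishes the proof.
\end{proof}

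\section{Counting tangencies}\label{sec:tangency}

If $|z-\tilde z|\approx d$ and $|z-\tilde z|_{\omega,d}\lessapprox1$, then the wave fronts of $z$ and $\tilde z$ are tangent in the direction $\omega$. A set of dimension close to one has such tangencies in few directions.

\begin{proposition}\label{prop:tangency}
There is $c=c(n)\in(0,\frac1{100})$ such that the following holds for all large $d$. Let $E$ be a subset of a cube of side $d$ in $\R^{n+1}$ with $\#E\le d^{1+c}$. For each $\omega\in d^{-1/2}\Z^m$ with $|\omega|\le8$, let $\cM_\omega$ be a family of pairwise disjoint pairs $\{z,\tilde z\}\subset E$ satisfying
\begin{equation}\label{eq:pair}
|z-\tilde z|\ge d^{1-c},\qquad|z-\tilde z|_{\omega,d}\le d^c .
\end{equation}
Then $\sum_\omega\#\cM_\omega\le d^{m/2-c}\#E$.
\end{proposition}

The first tool is an argument of K\H{o}v\'ari--S\'os--Tur\'an type, used for circles by Kolasa and Wolff \cite{KW}.

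\begin{lemma}\label{lem:KST}
Let $0<r\le1$ and $0<\kappa\le1/2$, and let $Y_1,Y_2$ be nonempty finite subsets of a ball of radius $O(1)$. Suppose that for each $z\in Y_1$ there is a set of $\omega\in B(0,10)$ of measure at least $\kappa$ for which some $\tilde z\in Y_2$ satisfies
\begin{equation}\label{eq:joined}
|t-\tilde t|\ge\kappa,\qquad|\ell_\omega(z-\tilde z)|+|\ell'_\omega(z-\tilde z)|\le r/\kappa .
\end{equation}
Then $N_r(Y_1)\lesssim\kappa^{-C}r^{n^2-1}N_r(Y_2)^{n+1}$, where $C=C(n)$.
\end{lemma}

\begin{proof}
The claim is trivial unless $r\ll\kappa^3$. Changing $\kappa$ by a constant factor, we may assume that $Y_1$ and $Y_2$ are $r$-separated.

Put $\nu(\omega):=(1,\omega,h(\omega))$, so that $\ell_\omega(z)=\nu(\omega)\cdot z$. For a unit vector $e$, the function $e\cdot\nu$ has a directional derivative of order at most two that is bounded away from zero on $B(0,10)$. So the set of $\omega\in B(0,10)$ with $|e\cdot\nu(\omega)|\le\epsilon$ has measure $O(\epsilon^{1/2})$.

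Fix $z\in Y_1$ and choose $\omega_0,\dots,\omega_n$ successively from its set of directions, with each $\nu(\omega_j)$ at distance $\gtrsim\kappa^2$ from the span of its predecessors. Such tuples have measure at least $(\kappa/2)^{n+1}$, and they satisfy $|\det(\nu(\omega_j))_j|\gtrsim\kappa^{2n}$. Each of them yields a tuple $(\tilde z_0,\dots,\tilde z_n)\in Y_2^{n+1}$ through \eqref{eq:joined}. A given $\tilde z$ satisfies \eqref{eq:joined} only for $\omega$ in a set of diameter $O(r/\kappa^2)$. Hence $z$ yields $\gtrsim\kappa^Cr^{-m(n+1)}$ distinct tuples in $Y_2^{n+1}$.

Suppose that $z$ and $z^*$ yield the same tuple, with directions $\omega_j$ and $\omega_j^*$, and put $w=z-z^*$. Comparing the values of $\ell'_\omega(z^*-\tilde z_j)$ at $\omega_j$ and $\omega_j^*$ gives $|\omega_j-\omega_j^*|\lesssim\kappa^{-1}(|w|+r/\kappa)$. Taylor expansion of $\ell_\omega(z^*-\tilde z_j)$ about $\omega_j^*$ then gives
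\[
|\nu(\omega_j)\cdot w|\le|\ell_{\omega_j}(z-\tilde z_j)|+|\ell_{\omega_j}(z^*-\tilde z_j)|\lesssim r/\kappa+\kappa^{-2}|w|^2 .
\]
Therefore $\kappa^{2n}|w|\lesssim r/\kappa+\kappa^{-2}|w|^2$, so that either $|w|\gtrsim\kappa^{2n+2}$ or $|w|\lesssim\kappa^{-2n-1}r$. Consequently each tuple arises from $O(\kappa^{-C})$ points $z$. Double counting proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:tangency}]
Put $\delta=1/d$, and let $X\subset[0,1]^{n+1}$ be a translate of $\delta E$. Regard the pairs in $\cM_\omega$ as edges of colour $\omega$ in a multigraph on $X$. Edges at a common vertex have distinct colours, and an edge $\{z,\tilde z\}$ of colour $\omega$ satisfies
\[
|\ell_\omega(z-\tilde z)|\le\delta^{1-c},\qquad|\ell'_\omega(z-\tilde z)|\le\delta^{1/2-c},\qquad|t-\tilde t|\gtrsim\delta^c .
\]
Suppose that there are more than $\delta^{c-m/2}\#X$ edges. In this proof $A\lessapprox B$ means $A\lesssim\delta^{-Cc}B$ with $C=C(n)$.

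By deleting vertices of small degree one at a time, one sees that a multigraph with vertex set $V\neq\varnothing$ and at least $\Delta\#V$ edges has a nonempty subgraph with all degrees at least $\Delta$. We call this \emph{pruning}. Thickening each colour to a $\delta^{1/2}$-cube, Lemma \ref{lem:KST} gives the following. If each point of $Y_1$ is joined to $Y_2$ by $\gtrapprox\delta^{-m/2}$ edges, then
\begin{equation}\label{eq:KST}
N_r(Y_1)\lessapprox r^{n^2-1}N_r(Y_2)^{n+1},\qquad\delta^{1/2}\le r\le1 .
\end{equation}
Prune the graph and take $Y_1=Y_2$ and $r=\delta^{1/2}$. This gives $\#X\gtrapprox\delta^{-(n^2-1)/(2n)}$. For $n\ge3$ the exponent is at least $4/3$, which contradicts $\#X\le\delta^{-1-c}$ if $c$ is small. From now on $n=2$.

\smallskip
\emph{Step 1: non-concentration.}
Let $C_1$ be a large constant. For dyadic $r\in[\delta^{1/2},1]$, let $H_r$ consist of the points of $X$ whose dyadic $r$-cube contains more than $\delta^{-C_1c}r^{3/2}\#X$ points of $X$. Then $N_r(H_r)\le\delta^{C_1c}r^{-3/2}$.

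We claim that fewer than $\delta^{2c-1/2}\#X$ edges meet $H_r$. Otherwise, prune the graph formed by these edges, and let $Y$ be the resulting vertex set. By \eqref{eq:KST}, $N_r(Y)\gtrapprox r^{-3/2}$. Since all neighbours of $Y\setminus H_r$ lie in $H_r$, \eqref{eq:KST} also gives
\[
N_r(Y)\le N_r(H_r)+N_r(Y\setminus H_r)\lessapprox N_r(H_r)+r^3N_r(H_r)^3\lesssim\delta^{C_1c}r^{-3/2}.
\]
The implicit exponents do not depend on $C_1$, so this is impossible for a suitable absolute constant $C_1$.

Thus at least half of the edges have both ends in $X_0:=X\setminus\bigcup_rH_r$. Discard the others, and let $\mu$ be counting measure on $X_0$ divided by $\#X$. Then
\begin{equation}\label{eq:Frostman}
\mu(B(z,r))\lessapprox\max\{r,\delta^{1/2}\}^{3/2}\qquad\text{for all $z$ and $r>0$}.
\end{equation}

\smallskip
\emph{Step 2: rich planks.}
Put $\rho:=\delta^{3/5}$. For each $\omega_0\in\rho^{1/2}\Z$ with $|\omega_0|\le9$, tile the slab $|t|\le1$ by the planks
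\[
P=\{z:|t|\le1,\ \rho^{-1}\ell_{\omega_0}(z)\in[i,i+1),\ \rho^{-1/2}\ell'_{\omega_0}(z)\in[j,j+1)\},\qquad i,j\in\Z.
\]
Assign each edge, of colour $\omega$ say, to one plank with $|\omega-\omega_0|\le\rho^{1/2}$ which contains one of its ends. Both ends then lie in a fixed dilate $P^*$ of $P$. The number of edges assigned to $P$ is $\lesssim(\rho/\delta)^{1/2}\#(X_0\cap P^*)$. Call $P$ \emph{rich} if this number is nonzero and at least $\delta^{2c}(\rho/\delta)^{1/2}\#(X_0\cap P^*)$. The other planks receive $O(\delta^{2c-1/2}\#X)$ edges in total. Hence
\begin{equation}\label{eq:rich}
\rho^{1/2}\sum_{P\text{ rich}}\mu(P^*)\gtrapprox1 .
\end{equation}

Given a rich plank, prune the graph of its edges and apply \eqref{eq:Lorentz} with $\theta=\rho^{1/2}$. The vertices now lie in a ball of radius $O(1)$, and the colours are $r$-separated points of $[-1,1]$, where $r=(\delta/\rho)^{1/2}=\delta^{1/5}$. Every vertex has $\gtrapprox r^{-1}$ colours, and the edges satisfy $|\tilde\ell_{\tilde\omega}|+|\tilde\ell'_{\tilde\omega}|\lessapprox r$. Lemma \ref{lem:KST} gives $\#(X_0\cap P^*)\gtrapprox r^{-3/2}=\delta^{-3/10}$. So the number of rich planks for each $\omega_0$ is at most some
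\begin{equation}\label{eq:J}
J\lessapprox\delta^{-7/10}.
\end{equation}

\smallskip
\emph{Step 3: a projection estimate.}
We show that \eqref{eq:Frostman}, \eqref{eq:rich} and \eqref{eq:J} are incompatible. The frequency decomposition is modelled on \cite{GGGHMW}. Write $\omega$ for $\omega_0$. Let $\phi\ge0$ be a Schwartz function which is at least $1$ on a large fixed ball and has Fourier support in the unit ball. Put
\[
g_\omega:=\sum_{P\text{ rich}}\phi(\rho^{-1}\ell_\omega-i,\rho^{-1/2}\ell'_\omega-j,t),\qquad g:=\rho^{1/2}\sum_\omega g_\omega ,
\]
where the first sum runs over the planks belonging to $\omega$. Then $\int g\ud\mu\gtrapprox1$, $\|g_\omega\|_\infty\lesssim1$ and $\|g_\omega\|_2^2\lesssim J\rho^{3/2}$. The frequencies of $g_\omega$ have the form
\[
\zeta=\lambda(1,\omega,h(\omega))+\lambda'(0,1,h'(\omega))+\lambda''(0,0,1),
\]
with $|\lambda|\le\rho^{-1}$, $|\lambda'|\le\rho^{-1/2}$ and $|\lambda''|\le1$. Decompose each $g_\omega$ by smooth dyadic cutoffs into $O(\log^2d)$ pieces, on which
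\[
1+|\lambda|+|\lambda'|\sim\Lambda,\qquad\Lambda^{1/2}+|\lambda'|\sim\Lambda' .
\]
Here $\Lambda^{1/2}\le\Lambda'\le\Lambda\lesssim\rho^{-1}$ and $\Lambda'\lesssim\rho^{-1/2}$. The cutoffs have kernels bounded in $L^1$, so the pieces satisfy the same bounds as $g_\omega$. Fix $(\Lambda,\Lambda')$, let $G$ be the corresponding part of $g$, and put $\theta:=\Lambda'/\Lambda\gtrsim\rho^{1/2}$. Write $G=\sum_IG_I$ by grouping the $\omega$ into intervals $I$ of length $\theta$. Then $\|G_I\|_\infty\lesssim\theta$.

A given $\zeta$ lies in the Fourier support of $O(\rho^{-1/2}/\Lambda')$ of the pieces. To see this, regard $\lambda=\zeta_1$, $\lambda'=\zeta_2-\omega\zeta_1$ and $\lambda''$ as functions of $\omega$, and note that $\partial_\omega\lambda''=-\lambda'h''(\omega)$. If $\Lambda'\gg\Lambda^{1/2}$, the conditions $|\lambda'|\sim\Lambda'$ and $|\lambda''|\le1$ confine $\omega$ to two intervals of length $O(1/\Lambda')$. If $\Lambda'\sim\Lambda^{1/2}\gg1$, then $|\lambda|\sim\Lambda$, and $|\lambda'|\lesssim\Lambda'$ confines $\omega$ to one such interval. The case $\Lambda\sim1$ is trivial. By Plancherel's theorem,
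\[
\|G_I\|_2^2\lesssim\rho\cdot\frac{\rho^{-1/2}}{\Lambda'}\cdot\theta\rho^{-1/2}\cdot J\rho^{3/2}=\frac{\theta J\rho^{3/2}}{\Lambda'} .
\]
If $\theta\ll1$, the frequencies of $G_I$ satisfy $|\zeta_1|\sim\Lambda$, $\dist(\zeta_2/\zeta_1,I)\lesssim\theta$ and $\zeta_3/\zeta_1=h(\zeta_2/\zeta_1)+O(\theta^2)$. So \eqref{eq:dec} applies with $L=\theta^{-2}$ after a dilation, separately for each sign of $\zeta_1$. If $\theta\sim1$, we use the triangle inequality instead. In both cases,
\[
\|G\|_6^6\lessapprox\theta^{-2}\sum_I\|G_I\|_\infty^4\|G_I\|_2^2\lesssim\Lambda^{-2}\Lambda'J\rho^{3/2}.
\]
Since $G$ has frequencies $O(\Lambda)$, \eqref{eq:Frostman} gives
\[
\int|G|^6\ud\mu\lessapprox\Lambda\Lambda'\max\{\Lambda^{-3/2},\delta^{3/4}\}J\rho^{3/2}\lesssim J\max\{\rho^{5/4},\delta^{3/4}\}=J\delta^{3/4}.
\]
Here we used $\Lambda^{-1/2}\Lambda'\le(\Lambda')^{1/2}\lesssim\rho^{-1/4}$ and $\Lambda\Lambda'\lesssim\rho^{-3/2}$. By \eqref{eq:J} and H\"older's inequality, $\int g\ud\mu\lessapprox\delta^{1/120}$. This is a contradiction if $c$ is small and $d$ is large.
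\end{proof}

\section{Estimates on small cubes}\label{sec:small}

From now on $c$ is the constant of Proposition \ref{prop:tangency} and $\eta:=c/(10n)$. Let $(h,q_0)$ be admissible, and let $f\in L^2$ with $|f|\le1$. Fix a real $\psi\in C_c^\infty(B(0,1))$ with $\|\psi\|_2=1$. Let $v_{\omega,d}$ be obtained from $v$ by the spatial multiplier $\psi(d^{1/2}(\xi'/\xi_1-\omega))$. For $1\le d\le R$ and $t\sim R$, \eqref{eq:far} gives
\begin{gather}
|v_{\omega,d}(z)|\lesssim d^{-m/2},\label{eq:sup}\\
|v_{\omega,d}(z)|\lesssim\rho^{-N}\quad\text{if $\rho\geq 1$ and $f=0$ on }S_{\omega,d}(z;\rho,\rho).\label{eq:tail}
\end{gather}
The same bounds hold for $v$ itself, with $\omega=0$ and $d=1$.

Let $E\subset\R^n\times[R,2R]$ be $1$-separated, and let $Q$ be a cube of side $d\le R$ that meets $E$. Let $t_Q$ be the time coordinate of some point of $E\cap Q$. Define
\begin{gather*}
\cN_Q:=\{(\omega,x):|\omega|\le7,\ |(x,t_Q)-z|_{\omega,d}\le d^\eta\text{ for some }z\in E\cap Q\},\\
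e_Q:=d^{m/2}\iint_{\cN_Q}|v_{\omega,d}(x,t_Q)|^2\ud x\ud\omega .
\end{gather*}
Thus $e_Q$ is the energy of the wave packets at scale $d$ that pass near $E\cap Q$. The next estimate is close in spirit to the wave packet density estimates of \cite{GHLW}.

\begin{proposition}\label{prop:small}
If $Q$ has side $L\le R^{1/2}$, then
\[
\sum_{z\in E\cap Q}|v(z)|^{q_0}\lesssim L^\varepsilon e_Q+L^{-N}.
\]
\end{proposition}

\begin{proof}
Write $q=q_0$ and fix a small $\epsilon>0$. We may assume that $L$ is large. In this proof $A\lessapprox B$ means $A\lesssim L^{C\epsilon}B$, and \emph{negligible} means $O(L^{-N})$. Let $K_{\omega,L}$ be as in Lemma \ref{lem:kernel} with $a=\tilde b$, and put
\[
g_\omega(x):=\one_{\cN_Q}(\omega,x)v_{\omega,L}(x,t_Q),\qquad w_\omega(z):=\int K_{\omega,L}(z-(x,t_Q))g_\omega(x)\ud x .
\]
The functions $g_\omega$ are supported in a common ball of radius $O(L)$. Without the factor $\one_{\cN_Q}$, the integral $L^{m/2}\int w_\omega\ud\omega$ would equal $v$, because $\|\psi\|_2=1$. By \eqref{eq:near} and \eqref{eq:sup}, it therefore differs negligibly from $v$ at each point of $E\cap Q$.

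The operation $L^{m/2}\int\ud\omega$ is an average of sums over translates of $L^{-1/2}\Z^m$. Fix one translate, let $\omega$ range over it, and put $e:=\sum_\omega\|g_\omega\|_2^2$. The average of $e$ over the translates is $e_Q$. Choose a Schwartz function $\chi$ with $|\chi|\ge1$ on $[-1,1]$ and $\supp\widehat\chi\subset[-1,1]$. Then $F_\omega:=\chi((t-t_Q)/L)w_\omega$ is an $L$-family. By the inequalities of Jensen and Bernstein, it suffices to prove
\begin{equation}\label{eq:goal}
\Big\|\sum_\omega F_\omega\Big\|_q^q\lessapprox e+L^{-N}.
\end{equation}

\smallskip
\emph{Case (a).}
We have $\|F_\omega\|_2^2\lesssim L\|g_\omega\|_2^2$. By \eqref{eq:near} and \eqref{eq:sup}, $\|F_\omega\|_\infty\lesssim L^{-m/2}$. Since $m(q-2)/2=2$, \eqref{eq:goal} follows from \eqref{eq:dec}.

\smallskip
\emph{Case (b).}
Now $q/2=1+1/m$ and $q\beta(q)=1$. For each $\omega$, tile $\R^n$ by translates of the cell $\{0\le\ell_\omega(x,0)<1,\ x'\in[0,L^{1/2})^m\}$. Let $\pi$ denote a direction $\omega$ together with one of its cells, with centre $x_\pi$. Let $g_\pi$ be the restriction of $g_\omega$ to the cell, let $w_\pi$ be the corresponding part of $w_\omega$, and put $a_\pi:=\|g_\pi\|_2$. We keep only the $L^{O(1)}$ indices with $a_\pi\ne0$. Note that $\sum a_\pi^2=e$.

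Times with $|t-t_Q|>L^{1+\epsilon}$ contribute negligibly to $\|F_\omega\|_q$. At the other times, \eqref{eq:near} shows that only the $O(L^{2n\epsilon})$ cells with $|z-(x_\pi,t_Q)|_{\omega,L}\le L^{2\epsilon}$ matter for $w_\omega(z)$, up to an error of negligible $L^q$ norm. Put $T:=L^2$. We apply the square function estimate, and then \eqref{eq:hypLS} with initial time $t_Q-T$, extended to $\ell^2$-valued data by Khintchine's inequality. Up to negligible terms,
\begin{equation}\label{eq:back}
\Big\|\sum_\omega F_\omega\Big\|_q^q\lessapprox\int_{|t-t_Q|\le L^{1+\epsilon}}\Big(\sum_\pi|w_\pi|^2\Big)^{q/2}\lessapprox T\int\Big(\sum_\pi|w_\pi(y,t_Q-T)|^2\Big)^{q/2}\ud y .
\end{equation}

Put $S_\pi:=S_{\omega,L}((x_\pi,T);L^{3\epsilon},L^{3\epsilon})$ and $\mathsf V:=T^mL^{-m/2}$, so that $|S_\pi|\lessapprox\mathsf V$. We have $|K_{\omega,L}(-z)|=|K_{\omega,L}(z)|$ and $\|g_\pi\|_1\le L^{m/4}a_\pi$. So \eqref{eq:far} and Lemma \ref{lem:shadow} give
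\[
|w_\pi(y,t_Q-T)|\lesssim\mathsf V^{-1/2}a_\pi\one_{S_\pi}(y),
\]
again up to an error of negligible $L^q$ norm. Let $H:=\sum_\pi a_\pi^2\one_{S_\pi}$, so that $\|H\|_1\lessapprox\mathsf Ve$. We claim that
\begin{equation}\label{eq:Cordoba}
\|H\|_2^2\lessapprox L^{-m/2}\mathsf Ve .
\end{equation}
Since $1\le q/2\le2$, H\"older's inequality then gives $\int H^{q/2}\lessapprox L^{-1/2}\mathsf Ve$. Up to negligible terms, the right side of \eqref{eq:back} is thus $\lessapprox T\mathsf V^{-1/m}L^{-1/2}e=e$, which is \eqref{eq:goal}.

To prove \eqref{eq:Cordoba}, we first note that for all $\omega$, all $x_0$ and $1\le k\le L$,
\begin{equation}\label{eq:box}
\int_{|(x-x_0,0)|_{\omega,L}\le k}|v_{\omega,L}(x,t_Q)|^2\ud x\lessapprox kL^{-m/2}.
\end{equation}
Indeed, $kL\le R$. By Lemma \ref{lem:shadow}, the shadows $S_{\omega,L}((x,t_Q);L^\epsilon,L^\epsilon)$ of all the points in this integral lie in a single set of measure $\lessapprox kR^mL^{-m/2}$. Plancherel's theorem bounds the contribution of $f$ on this set, and \eqref{eq:tail} bounds the rest.

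We now follow C\'ordoba \cite{Cordoba}. Fix $\pi$, and suppose that $S_\pi$ meets $S_{\tilde\pi}$, where $\tilde\pi$ has direction $\tilde\omega$. Since $|x_\pi-x_{\tilde\pi}|\lesssim L$ and $L/T\le L^{-1/2}$, we have $|\omega-\tilde\omega|\lessapprox L^{-1/2}$. Put
\[
k:=1+L^{-1/2}|x'_\pi-x'_{\tilde\pi}|\lesssim L^{1/2}.
\]
The second part of \eqref{eq:min}, at a common point of the two shadows, gives $|\ell_{\tilde\omega}(x_\pi-x_{\tilde\pi},0)|\lessapprox k$. So the cell of $\tilde\pi$ lies in the set where $|(x-x_\pi,0)|_{\tilde\omega,L}\lessapprox k$. By \eqref{eq:box}, the sum of $a_{\tilde\pi}^2$ over all such $\tilde\pi$ with $k$ in a given dyadic range is $\lessapprox kL^{-m/2}$.

On the other hand, $\Gamma(x_\pi-y,T)-\Gamma(x_{\tilde\pi}-y,T)$ depends only on $y'$. Because $-\nabla^2\Psi\sim I$, its derivative in the direction of $x'_\pi-x'_{\tilde\pi}$ has constant sign and size $\sim|x'_\pi-x'_{\tilde\pi}|/T$. For $k\ge2$, the projection of $S_\pi\cap S_{\tilde\pi}$ to the $y'$ variables therefore meets each line in that direction in a set of length $\lessapprox TL^{-1/2}/k$. Hence $|S_\pi\cap S_{\tilde\pi}|\lessapprox\mathsf V/k$, which is also trivially true for $k<2$. Summing over the dyadic ranges gives $\sum_{\tilde\pi}a_{\tilde\pi}^2|S_\pi\cap S_{\tilde\pi}|\lessapprox L^{-m/2}\mathsf V$, and \eqref{eq:Cordoba} follows.
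\end{proof}

\section{Propagation of energy}\label{sec:energy}

Here we prove Proposition \ref{prop:main}. The number of scales between $L$ and $R$ is unbounded, so the energies at consecutive scales must be compared with constant exactly one; a similar need arises in \cite{TaoCone}.

We may assume that $L$ is large, since $|v|\lesssim1$. Let $A$ be a large integer, to be chosen depending only on $n$ and $\bH$. Put $d_j:=A^jL$ for $0\le j\le J$, where $d_J\le R<Ad_J$.

\subsection*{Preparing the set $E$}
Let $\cQ_j$ be nested grids of cubes of side $d_j$ with a common origin. Choose the origin at random in $[0,d_J)^{n+1}$. A given point is then within $d_j^{1-c/2}$ of the boundary of a cube of $\cQ_j$ with probability $O(d_j^{-c/2})$. So for some origin, only $O(L^{-c/2}\#E)$ points of $E$ have this property for some $j$. Their contribution to \eqref{eq:main} is acceptable, and we discard them.

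Call $Q\in\cQ_j$ \emph{heavy} if $\#(E\cap Q)>d_j^{1+c}$. For each heavy cube, pick $z_Q\in E\cap Q$ and include in $Z$ the shadow $S_{0,1}(z_Q;Cd_j^{1+2\eta},Cd_j^\eta)$. Its measure is
\[
\lesssim d_j^{1+(m+2)\eta}R^m\le d_j^{-c/2}R^m\#(E\cap Q).
\]
These shadows have total measure $O(L^{-c/2}R^m\#E)$. By Lemma \ref{lem:shadow} and \eqref{eq:tail}, $|v|\lesssim L^{-N}$ at all points of $E$ in heavy cubes. We discard those points too, and continue to write $E$ for the remaining set. Only cubes that meet this set are considered below. Each $Q\in\cQ_j$ now contains at most $d_j^{1+c}$ points of $E$. Points of $E$ in different cubes of $\cQ_j$ are at distance at least $d_j^{1-c/2}\ge(Ad_j)^{1-c}$.

\subsection*{Removing the tangencies}
Let $Q\in\cQ_j$ with $j\ge1$, and put $d=d_j$. For each $\omega_0\in d^{-1/2}\Z^m$ with $|\omega_0|\le8$, choose a maximal family $\cM_{\omega_0}$ of disjoint pairs in $E\cap Q$ that satisfy \eqref{eq:pair}. For each point $z$ of each such pair, include $S_{\omega_0,d}(z;Cd^{3\eta},Cd^\eta)$ in $Z$. By Proposition \ref{prop:tangency}, the measure added for $Q$ is
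\[
\lesssim d^{m/2-c}\#(E\cap Q)\cdot d^{(m+3)\eta}R^md^{-m/2}\le d^{-c/2}R^m\#(E\cap Q).
\]
This completes the definition of $Z$, which has the required size.

Let $f$ vanish on $Z$. Suppose that $|\omega|\le7$ and that $z,\tilde z\in E\cap Q$ lie in different cubes of $\cQ_{j-1}$. We claim that
\begin{equation}\label{eq:double}
\max\{|(x,t_Q)-z|_{\omega,d},|(x,t_Q)-\tilde z|_{\omega,d}\}\le d^\eta\quad\Longrightarrow\quad|v_{\omega,d}(x,t_Q)|\lesssim d^{-N}.
\end{equation}
Let $\omega_0$ be a lattice point nearest to $\omega$. By \eqref{eq:tilt}, the pair $\{z,\tilde z\}$ satisfies \eqref{eq:pair} for $\omega_0$. By maximality one of its points belongs to a pair in $\cM_{\omega_0}$. Lemma \ref{lem:shadow} shows that $S_{\omega,d}((x,t_Q);d^\eta,d^\eta)\subset Z$, and \eqref{eq:tail} proves the claim.

\subsection*{Comparing consecutive scales}
For a cube $Q$ of side $d$, define $W_Q:L^2(\R^n)\to L^2(\R^m\times\R^n)$ by
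\[
W_Qg(\omega,\cdot):=d^{m/4}\Big(\psi\big(d^{1/2}(\xi'/\xi_1-\omega)\big)e^{it_Q\bar h(\xi)}\widehat g(\xi)\Big)^\vee .
\]
This is an isometry. With $v_0:=v(\cdot,0)$ we have $e_Q=\|\one_{\cN_Q}W_Qv_0\|_2^2$, and $|W_Qv_0|\lesssim1$ by \eqref{eq:sup}.

Let $Q\in\cQ_j$ with $j<J$. Let $Q^+\in\cQ_{j+1}$ be its parent, of side $d^+=Ad$, and put
\[
\cN_Q^+:=\{(\tilde\omega,\tilde x):|\tilde\omega|\le7,\ |(\tilde x,t_{Q^+})-z|_{\tilde\omega,d^+}\le(d^+)^\eta\text{ for some }z\in E\cap Q\}.
\]
Let $\tilde b(D)$ be the Fourier multiplier with symbol $\tilde b$. The operator $\mathcal T:=W_Q\tilde b(D)W_{Q^+}^*$ has norm at most one, and $W_Qv_0=\mathcal TW_{Q^+}v_0$. Its kernel $\mathcal T(\omega,x;\tilde\omega,\tilde x)$ vanishes unless $|\tilde\omega|\le7$ and $|\omega-\tilde\omega|\le2d^{-1/2}$. By \eqref{eq:near}, it is bounded by
\[
C_{A,N}\big(1+|(x,t_Q)-(\tilde x,t_{Q^+})|_{\tilde\omega,d^+}\big)^{-N}.
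\]
Suppose that $(\omega,x)\in\cN_Q$, as witnessed by $z\in E\cap Q$, and that $|\omega-\tilde\omega|\le2d^{-1/2}$. Then \eqref{eq:tilt} gives
\[
|(x,t_Q)-z|_{\tilde\omega,d^+}\le|(x,t_Q)-z|_{\tilde\omega,d}\le C_0d^\eta ,
\]
with $C_0$ independent of $A$. Fix $A$ so that $A^\eta\ge2C_0$. If in addition $|\tilde\omega|\le7$ and $(\tilde\omega,\tilde x)\notin\cN_Q^+$, it follows that $|(x,t_Q)-(\tilde x,t_{Q^+})|_{\tilde\omega,d^+}\ge\frac12(d^+)^\eta$. The sets $\cN_Q$ and $\cN_Q^+$ have measure $d^{O(1)}$. Therefore
\[
\|\one_{\cN_Q}W_Qv_0\|_2\le\|\mathcal T(\one_{\cN_Q^+}W_{Q^+}v_0)\|_2+O(d^{-N})\le\|\one_{\cN_Q^+}W_{Q^+}v_0\|_2+O(d^{-N}),
\]
and squaring gives $e_Q\le\|\one_{\cN_Q^+}W_{Q^+}v_0\|_2^2+O(d^{-N})$.

As $Q$ ranges over the children of $Q^+$, the sets $\cN_Q^+$ lie in $\cN_{Q^+}$. Where two of them overlap, $W_{Q^+}v_0=O(d^{-N})$ by \eqref{eq:double}. Hence
\[
\sum_{Q\subset Q^+}e_Q\le e_{Q^+}+O(d^{-N}).
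\]
At most $\#E$ cubes occur at each scale, and $O(1)$ cubes occur in $\cQ_J$. Iterating, we obtain
\[
\sum_{Q\in\cQ_0}e_Q\le\sum_{Q\in\cQ_J}e_Q+O(L^{-N}\#E)\lesssim R^{-m}\|f\|_2^2+L^{-N}\#E .
\]
By Proposition \ref{prop:small}, $\sum_{z\in E}|v(z)|^{q_0}\lesssim L^\varepsilon R^{-m}\|f\|_2^2+L^{-N}\#E$. H\"older's inequality gives \eqref{eq:main}. This proves Proposition \ref{prop:main}, and with it Theorem \ref{thm:removal}.\qed

\section{Lorentz rescaling}\label{sec:Lorentz}

As observed in \cite{BS}, Lorentz rescaling does not preserve $\hw$. For this reason we need Theorem \ref{thm:removal} uniformly over the rescaled phases.

\begin{lemma}\label{lem:sector}
Let $R\ge1$ and $R^{-1/2}\lesssim\theta\le1$. Suppose that $\widehat f$ is supported in the intersection of $\{\frac12\le|\xi|\le2\}$ with a sector of aperture $O(\theta)$. Then
\begin{equation}\label{eq:sector}
\|\hw f\|_{L^q(\R^n\times[R,2R])}\lesssim\theta^{\gamma(p,q)}R^{\beta(p)}\|f\|_p
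\end{equation}
if $q_*<p=q<\infty$. If $\theta\sim R^{-1/2}$, the same holds for all $1\le p\le q\le\infty$.
\end{lemma}

\begin{proof}
After a finite decomposition and a rotation, we may assume that $\theta$ is less than a small constant $\theta_0$ and that $|\xi'|\le\theta\xi_1$ on $\supp\widehat f$. On $B(0,20)$,
\[
h_\theta(\omega):=\theta^{-2}\big(\sqrt{1+\theta^2|\omega|^2}-1\big)=\tfrac12|\omega|^2+O(\theta^2),
\]
with the same bound for all derivatives of the error. Cutting off the error outside $B(0,10)$ places all the $h_\theta$ in one class $\bH$. If $f(x)=\tilde f(x_1,\theta x')$ and $\tilde f$ has Fourier support in $\Xi_6$, then
\begin{equation}\label{eq:rescale}
\hw f(x)=V_{h_\theta}\tilde f(x_1+t,\theta x',\theta^2t).
\end{equation}
Our $\tilde f$ has Fourier support in $\Xi_4$. By \eqref{eq:rescale}, the estimate \eqref{eq:sector} is equivalent to
\[
\|V_{h_\theta}\tilde f\|_{L^q(\R^n\times[\theta^2R,2\theta^2R])}\lesssim(\theta^2R)^{\beta(p)}\|\tilde f\|_p .
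\]
If $\theta^2R\sim1$, this follows from Young's inequality. Otherwise it follows from Theorem \ref{thm:removal}, once we check that $(h_\theta,q_*)$ is admissible uniformly in $\theta$.

Over $\Xi_6$, the surface $\tau=\bar h_\theta(\xi)$ is part of the cone $(2\xi_1+\theta^2\tau)\tau=|\xi'|^2$. This is the image of the light cone under a linear map which, together with its inverse, is bounded uniformly in $\theta$. So condition (b) follows from Theorem B.

It remains to check \eqref{eq:hypLS}, where we may assume $R\ge\theta_0^{-1}$. Since $\gamma(q_*,q_*)=0$, Theorem A and \eqref{eq:rescale} give \eqref{eq:hypLS} with the constant $R^{\beta(q_*)}(R/\theta^2)^\varepsilon$. This suffices if $\theta\ge1/R$. If $\theta<1/R$, then $h_\theta-h_{1/R}$ and its derivatives are $O(R^{-2})$. For $|t|\le2R$, the functions $V_{h_\theta}\tilde f(\cdot,t)$ and $V_{h_{1/R}}\tilde f(\cdot,t)$ then differ by convolution with a kernel bounded in $L^1$. So this case reduces to $\theta=1/R$.
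\end{proof}

\section{Proof of Theorems \ref{thm:main} and \ref{thm:general}}\label{sec:proof}

\subsection*{The critical line}
Lemma \ref{lem:sector} with $\theta=1$ gives \eqref{eq:scaled} for $\hw$ when $q_*<p=q<\infty$. We next prove \eqref{eq:scaled} when $\gamma(p,q)=0$ and $2<p<q_*$, adapting \cite{TVV,Lee03}. Write $\Omega_R:=\R^n\times[R,2R]$.

Let $f_1,f_2$ have frequencies $|\xi|\sim1$ in two sectors of aperture $O(\theta)$ at angular distance $\sim\theta$. Wolff's bilinear theorem \cite{WolffCone}, after Lorentz rescaling, states that
\[
\|\hw f_1\,\hw f_2\|_{L^{q/2}(\R^{n+1})}\lesssim\theta^{2\gamma(2,q)}\|f_1\|_2\|f_2\|_2,\qquad q>\frac{2(n+3)}{n+1}.
\]
We interpolate this with Lemma \ref{lem:sector}, using smooth cutoffs to slightly larger sectors. The point $(\frac12,\frac{n+1}{2(n+3)})$ lies strictly above the critical line, and $P_*$ lies on it. So for $\theta\gtrsim R^{-1/2}$,
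\begin{equation}\label{eq:bilinear}
\|\hw f_1\,\hw f_2\|_{L^{q/2}(\Omega_R)}\lesssim\theta^{2\gamma(p,q)}R^{2\beta(p)}\|f_1\|_p\|f_2\|_p
\end{equation}
holds in a neighbourhood of each point of the critical line with $2<p<q_*$. If $\theta\sim R^{-1/2}$, Lemma \ref{lem:sector} shows that no separation is needed.

We may assume that $\widehat f$ is supported in a narrow sector around the $\xi_1$-axis. For a dyadic cube $\tau\subset\R^m$, let $\widehat f_\tau$ be the restriction of $\widehat f$ to the set where $\xi'/\xi_1\in\tau$. For cubes of a fixed size and $2\le p<\infty$,
\[
\sum_\tau\|f_\tau\|_p^p\lesssim\|f\|_p^p .
\]
For smooth cutoffs this follows by interpolation between $p=2$ and $p=\infty$, and the sharp cutoffs are products of $2m$ half-space multipliers. A Whitney decomposition gives
\[
(\hw f)^2=\sum_{R^{-1/2}\lesssim\theta\lesssim1}B_\theta,\qquad B_\theta:=\sum_{\tau\sim\tau'}\hw f_\tau\,\hw f_{\tau'} .
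\]
Here $\theta$ is dyadic, and $\tau\sim\tau'$ are cubes of side $\theta$ at distance $\sim\theta$, or at distance $O(\theta)$ for the smallest $\theta$.

The terms of $B_\theta$ have spatial Fourier supports in boundedly overlapping sectors of aperture $O(\theta)$. Put $r/2:=\min\{q/2,(q/2)'\}$. Interpolation between $L^1$, $L^2$ and $L^\infty$ gives
\[
\|B_\theta\|_{L^{q/2}(\Omega_R)}\lesssim\Big(\sum_{\tau\sim\tau'}\|\hw f_\tau\,\hw f_{\tau'}\|_{L^{q/2}(\Omega_R)}^{r/2}\Big)^{2/r}.
\]
Near our part of the critical line we have $r\ge p$. This is clear if $q\le4$. If $q>4$, then $n=2$, and on the critical line $\frac1p+\frac1q=\frac13+\frac2{3p}>\frac12$, so that $\frac1r=\frac12-\frac1q<\frac1p$. Thus \eqref{eq:bilinear} yields
\begin{equation}\label{eq:Btheta}
\|B_\theta\|_{L^{q/2}(\Omega_R)}\lesssim\theta^{2\gamma(p,q)}R^{2\beta(p)}\|f\|_p^2 .
\end{equation}

We sum in $\theta$ by Bourgain's argument \cite{Bourgain}. Fix $(p,q)$ on the critical line with $2<p<q_*$, and normalise $R^{\beta(p)}\|f\|_p=1$. Choose $q_1<q<q_2$ close to $q$, and note that $q_i\gamma(p,q_i)=(n+1)(q_i/q-1)$. Given $\alpha>0$, put $\vartheta:=\alpha^{q/(n+1)}$. Apply \eqref{eq:Btheta} with $q_1$ when $\theta>\vartheta$, and with $q_2$ when $\theta\le\vartheta$. Summing the two geometric series, we obtain
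\[
|\{z\in\Omega_R:|\hw f|>\alpha\}|\lesssim\sum_{i=1}^2\alpha^{-q_i}\vartheta^{(n+1)(q_i/q-1)}=2\alpha^{-q}.
\]
This is the weak type version of \eqref{eq:scaled}. Since $p\le q$ and $\beta$ is affine in $1/p$, Marcinkiewicz interpolation along the critical line gives \eqref{eq:scaled} for $2<p<q_*$. Interpolation with $P_1$ extends it to the whole open segment $P_*P_1$.

\subsection*{Conclusion of the proof of Theorem \ref{thm:main}}
We now have \eqref{eq:dyadic} with $s=s_{p,q}$ on the open segments $P_0P_*$ and $P_*P_1$, and at $P_1$ and $P_2$. The function $s_{p,q}$ is affine in $(\frac1p,\frac1q)$ on each side of the critical line. An exponent pair with $p<q<\infty$ below that line lies between $P_1$ and a point of the open segment $P_0P_*$. A pair with $p<q$ and $p'<q$ above it lies between $P_2$ and a point of the open segment $P_*P_1$. So \eqref{eq:dyadic} holds with $s=s_{p,q}$ for all the exponents in the theorem.

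If $p<q$, the ray from $P_1$ through $(\frac1p,\frac1q)$ contains a further point of this kind, and $s_{p,q}$ is affine along the ray. If $p=q>q_*$, the same is true of the ray from $P_0$. Proposition \ref{prop:sum} now gives \eqref{eq:Besov}.\qed

\subsection*{Proof of Theorem \ref{thm:general}}
Put $q_0=\frac{2(n+1)}{n-1}$. Decoupling gives \eqref{eq:scaled} for $U_\varphi$ at $p=q=q_0$ with a loss of $R^\varepsilon$ \cite{BD,BHS}. Decompose the frequencies into finitely many sectors of a small fixed aperture $\theta$. In each of them, rotate, subtract a linear function from $\varphi$, and rescale as in \eqref{eq:rescale}. The resulting profile is a positive definite quadratic form up to an error $O(\theta)$ on $B(0,20)$. After cutting off the error it belongs to a class $\bH$, and it forms an admissible pair with $q_0$ by case (a) of Definition \ref{def:adm}. Theorem \ref{thm:removal} therefore gives \eqref{eq:dyadic} with $s=s_{q,q}$ for $q_0<p=q<\infty$.

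The Strichartz estimate \cite{Strichartz} holds for $U_\varphi$ by the usual $TT^*$ argument from \eqref{eq:stdkernel}. It is \eqref{eq:dyadic} with $s=s_{p,q}$ at $(p,q)=(2,q_0)$. Interpolation with $P_1$ covers the critical line for $q>q_0$, and interpolation between $P_1$ and $P_2$ covers $p=q'$. Interpolating in $p$ with $q$ fixed, we obtain \eqref{eq:dyadic} with $s=s_{p,q}$ for $q>q_0$ and $q'\le p\le q$. Proposition \ref{prop:sum} completes the proof as above.\qed

\begin{thebibliography}{99}

\bibitem{BHS} D.~Beltran, J.~Hickman and C.~D. Sogge. Variable coefficient Wolff-type inequalities and sharp local smoothing estimates for wave equations on manifolds. \emph{Anal. PDE}, 13:403--433, 2020.

\bibitem{BS} D.~Beltran and O.~Saari. $L^p-L^q$ local smoothing estimates for the wave equation via $k$-broad Fourier restriction. arXiv:2203.07923, 2022.

\bibitem{Bourgain} J.~Bourgain. Estimations de certaines fonctions maximales. \emph{C. R. Acad. Sci. Paris S\'er. I Math.}, 301:499--502, 1985.

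\bibitem{BD} J.~Bourgain and C.~Demeter. The proof of the $l^2$ decoupling conjecture. \emph{Ann. of Math. (2)}, 182:351--389, 2015.

\bibitem{Brenner} P.~Brenner. On $L_p-L_{p'}$ estimates for the wave-equation. \emph{Math. Z.}, 145:251--254, 1975.

\bibitem{CLL} C.-H. Cho, S.~Lee and W.~Li. Endpoint estimates for maximal operators associated to the wave equation. arXiv:2501.01686, 2025.

\bibitem{Cordoba} A.~C\'ordoba. The Kakeya maximal function and the spherical summation multipliers. \emph{Amer. J. Math.}, 99:1--22, 1977.

\bibitem{GGGHMW} S.~Gan, S.~Guo, L.~Guth, T.~L.~J. Harris, D.~Maldague and H.~Wang. On restricted projections to planes in $\R^3$. arXiv:2207.13844, 2022.

\bibitem{GHLW} S.~Gan, D.~He, X.~Li and S.~Wu. On local smoothing estimates for wave equations. arXiv:2502.05973v2, 2026.

\bibitem{GWZ} L.~Guth, H.~Wang and R.~Zhang. A sharp square function estimate for the cone in $\R^3$. \emph{Ann. of Math. (2)}, 192:551--581, 2020.

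\bibitem{HNS} Y.~Heo, F.~Nazarov and A.~Seeger. Radial Fourier multipliers in high dimensions. \emph{Acta Math.}, 206:55--92, 2011.

\bibitem{KW} L.~Kolasa and T.~Wolff. On some variants of the Kakeya problem. \emph{Pacific J. Math.}, 190:111--154, 1999.

\bibitem{Lee03} S.~Lee. Endpoint estimates for the circular maximal function. \emph{Proc. Amer. Math. Soc.}, 131:1433--1442, 2003.

\bibitem{LeeSeeger} S.~Lee and A.~Seeger. Lebesgue space estimates for a class of Fourier integral operators associated with wave propagation. \emph{Math. Nachr.}, 286:743--755, 2013.

\bibitem{MO} D.~Maldague and A.~Ortiz. Tangency counting for well-spaced circles. Preprint, 2025.

\bibitem{Miyachi} A.~Miyachi. On some estimates for the wave equation in $L^p$ and $H^p$. \emph{J. Fac. Sci. Univ. Tokyo Sect. IA Math.}, 27:331--354, 1980.

\bibitem{OAI} OpenAI. Local smoothing for the Euclidean wave equation. Preprint, 25 October 2026.

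\bibitem{Peral} J.~C. Peral. $L^p$ estimates for the wave equation. \emph{J. Funct. Anal.}, 36:114--145, 1980.

\bibitem{PRS} M.~Pramanik, K.~M. Rogers and A.~Seeger. A Calder\'on--Zygmund estimate with applications to generalized Radon transforms and Fourier integral operators. \emph{Studia Math.}, 202:1--15, 2011.

\bibitem{SS} W.~Schlag and C.~D. Sogge. Local smoothing estimates related to the circular maximal theorem. \emph{Math. Res. Lett.}, 4:1--15, 1997.

\bibitem{Sogge} C.~D. Sogge. Propagation of singularities and maximal functions in the plane. \emph{Invent. Math.}, 104:349--376, 1991.

\bibitem{Strichartz} R.~S. Strichartz. Restrictions of Fourier transforms to quadratic surfaces and decay of solutions of wave equations. \emph{Duke Math. J.}, 44:705--714, 1977.

\bibitem{TaoBR} T.~Tao. The Bochner--Riesz conjecture implies the restriction conjecture. \emph{Duke Math. J.}, 96:363--375, 1999.

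\bibitem{TaoCone} T.~Tao. Endpoint bilinear restriction theorems for the cone, and some sharp null form estimates. \emph{Math. Z.}, 238:215--268, 2001.

\bibitem{TV} T.~Tao and A.~Vargas. A bilinear approach to cone multipliers. II. Applications. \emph{Geom. Funct. Anal.}, 10:216--258, 2000.

\bibitem{TVV} T.~Tao, A.~Vargas and L.~Vega. A bilinear approach to the restriction and Kakeya conjectures. \emph{J. Amer. Math. Soc.}, 11:967--1000, 1998.

\bibitem{Temur} F.~Temur. The square function estimates for cones in arbitrary dimensions and elliptic quadrics. arXiv:2611.07085, 2026.

\bibitem{Wang1} X.~Wang. Wave packet density in local smoothing: refinements and limitations. arXiv:2609.34675, 2026.

\bibitem{Wang2} X.~Wang. OpenAI's proof of the local smoothing conjecture: a harmonic analytic perspective. arXiv:2611.30274, 2026.

\bibitem{WolffSurvey} T.~Wolff. Recent work connected with the Kakeya problem. In \emph{Prospects in mathematics (Princeton, NJ, 1996)}, pages 129--162. Amer. Math. Soc., 1999.

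\bibitem{Wolff00} T.~Wolff. Local smoothing type estimates on $L^p$ for large $p$. \emph{Geom. Funct. Anal.}, 10:1237--1288, 2000.

\bibitem{WolffCone} T.~Wolff. A sharp bilinear cone restriction estimate. \emph{Ann. of Math. (2)}, 153:661--698, 2001.

\end{thebibliography}

\end{document}
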